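\documentclass[letterpaper,12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cR}{\mathc]{R}}
\renewcommand{\cR}{\mathcal{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[The fundamental group and positive curvature on two-forms]
{On the fundamental group of manifolds with positive Weitzenb\"ock curvature on two-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}


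\begin{abstract}
We show that a closed Riemannian manifold has virtually free fundamental group whenever its Weitzenb\"ock curvature on two-forms is positive. In dimension four, positivity on self-dual two-forms is enough. This proves the conjecture of Gromov and Fraser on positive isotropic curvature in every even dimension, without Ricci flow. It also determines, up to finite covers and homotopy equivalence, the closed four-manifolds with half positive isotropic curvature, a class which contains the anti-self-dual manifolds of positive scalar curvature. The proof uses semigroup domination to estimate the Green operator on two-forms in $L^1$ and in $L^\infty$ at the same time. It also applies to complete simply connected manifolds with Ricci curvature bounded below, where it bounds the Urysohn $1$-width in terms of the volume of unit balls.
\end{abstract}
\maketitle

\section{Introduction}

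The Bochner technique turns a sign condition on the curvature term $\cR$ of the Weitzenb\"ock formula into the vanishing of a Betti number. On one-forms $\cR$ is the Ricci tensor, and the same sign condition also controls the fundamental group, which is finite by Myers' theorem. On two-forms the situation is different: $\cR$ is positive on $S^{n-1}\times S^1$ for $n\geq 4$, so the fundamental group can be infinite. The $L^2$ theory of the universal cover says little about which groups occur. For instance, the Laplacian on two-forms is invertible on $L^2$ over the hyperbolic space $\HH^n$ for all $n\geq 6$. We will see that the missing information is contained in the $L^1$ and $L^\infty$ theory.\medskip

Our first goal concerns a conjecture of Gromov \cite{Gro} and Fraser \cite{Fra}: \emph{a closed manifold with positive isotropic curvature has virtually free fundamental group}. This curvature condition was introduced by Micallef and Moore \cite{MM}, who showed that the simply connected examples are homotopy spheres. In even dimensions it implies that $\cR$ is positive on two-forms \cite{MW,Sea}. Fraser \cite{Fra} used minimal tori to exclude $\Z^2$ as a subgroup of the fundamental group when $n\geq 5$. The conjecture itself has been approached through Ricci flow with surgery. Dimension four is due to Hamilton \cite{Ham} and Chen, Tang and Zhu \cite{CTZ}, and dimensions $n\geq 12$ to Brendle \cite{Bre} and Huang \cite{Hua}. Z.~Chen \cite{Chen} extended Brendle's work to $n\geq 9$.\medskip

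Much less is known in dimension four when only one half of the condition is imposed, namely the positivity of $\cR$ on self-dual forms. This is called \emph{half positive isotropic curvature}. It holds for every anti-self-dual metric of positive scalar curvature, and Richard and Seshadri \cite{RS} showed that it is preserved by Ricci flow and by connected sums. The simply connected anti-self-dual case was described by LeBrun \cite{LeB}, and the conformally flat case is covered by \cite{CTZ}. To our knowledge the structure of the fundamental group has remained open, even for anti-self-dual metrics. We treat both problems together.

\begin{thm}\label{thmMain}
Let $M^n$ be a closed connected Riemannian manifold. Suppose that either
\begin{enumerate}[(i)]
\item $\cR$ is positive definite on two-forms, or
\item $n=4$, $M$ is oriented, and $\cR$ is positive definite on self-dual two-forms.
\end{enumerate}
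Then $\pi_1(M)$ has a free subgroup of finite index.
\end{thm}

The conclusion is optimal, since every finitely generated virtually free group occurs under hypothesis (i); see Proposition~\ref{propReal}. Combining the theorem with known topological results we obtain two classification statements. An empty connected sum is understood to be a sphere.

\begin{corl}\label{corPIC}
Let $M^n$ be a closed connected manifold of even dimension $n\geq 6$ with positive isotropic curvature. Then $\pi_1(M)$ is virtually free, and a finite cover of $M$ is homeomorphic to $\#\,k\,(S^{n-1}\times S^1)$ for some $k\geq 0$. If $n=6$, this cover is diffeomorphic to the connected sum.
\end{corl}

\begin{corl}\label{corHalf}
Let $M^4$ be a closed connected oriented manifold with half positive isotropic curvature. Then a finite cover of $M$ is homotopy equivalent to
\[
\#\,k\,(S^3\times S^1)\ \#\ l\,\CPb \qquad\text{for some } k,l\geq 0 .
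\]
In particular, this holds if $M$ is anti-self-dual and has positive scalar curvature.
\end{corl}

All of these connected sums do carry metrics of half positive isotropic curvature \cite{RS}. The cases of Corollary~\ref{corPIC} which go beyond the work cited above are $n=6$ and $n=8$. Wherever the Ricci flow classification is available it gives finer information, but it does not apply under the hypotheses of Theorem~\ref{thmMain}. We stress that we do not prove the Gromov--Fraser conjecture in odd dimensions, where $\cR$ contains terms that are not isotropic curvatures.\medskip

The machinery comes from the work of Charalambous and Gro{\ss}e \cite{CG} on the $L^p$ spectrum of Dirac operators, which builds on \cite{HSU,Stu}. They dominate the heat semigroup of a square Dirac operator by a scalar semigroup, prove exponential off-diagonal bounds for resolvent kernels, and so pass from $L^2$ to $L^1$ and $L^\infty$. They need subexponential volume growth in order to integrate these kernels. Our universal covers usually grow exponentially, and the positivity of $\cR$ takes the place of that assumption. Domination on covering spaces was used earlier for homological vanishing theorems by Elworthy and Rosenberg \cite{ER}, and $\ell^1$ consequences of the Lichnerowicz formula were obtained in \cite{WXY,MWXYZ}. The new step here is geometric. We apply the two endpoint estimates to a single one-form: the $L^\infty$ estimate along a geodesic, and the $L^1$ estimate along a detour of uncontrolled length.\medskip

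Our second goal is a quantitative statement for complete manifolds. Gromov \cite{Gro} expected manifolds with uniformly positive isotropic curvature to be one-dimensional at large scales. Ramachandran and Wolfson \cite{RW} showed that a bound of this kind, on the fill radius of the universal cover, would imply virtual freeness. Theorem~\ref{thmMain} is a consequence of the following result, which says that a path can avoid a point of a geodesic only by entering a highly collapsed region. We write $V(z,r)$ for the volume of the ball $B(z,r)$.

\begin{thm}\label{thmDetour}
Let $M^n$ be complete and connected, with $H^1(M;\R)=0$ and $\Ric\geq -K$ for some $K\geq 0$. Let $\sigma>0$. Suppose that $\cR\geq\sigma$ on two-forms, or that $n=4$, $M$ is oriented and $\cR\geq\sigma$ on self-dual two-forms. Then there are constants $C,\eps>0$, depending only on $n,K,\sigma$, with the following property. If $m$ lies on a minimizing geodesic from $x$ to $y$, and $c$ is any path from $x$ to $y$, then
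\[
\inf_{z\in c}V(z,1)\leq C\,e^{-\eps\,d(m,c)}.
\]
\end{thm}

\begin{corl}\label{corWidth}
Suppose in addition that $V(z,1)\geq v>0$ for all $z\in M$. Then $M$ is quasi-isometric to a tree, and there is a continuous map from $M$ to a graph whose fibers have diameter at most $C(n,K,\sigma)\log(2+1/v)$.
\end{corl}

Sections~\ref{sec2}--\ref{sec5} contain the proofs of Theorems~\ref{thmMain} and~\ref{thmDetour} and of Corollary~\ref{corWidth}. In Section~\ref{sec6} we deduce the two classification statements. In Section~\ref{sec7} we give examples, one of which shows that the volume bound in Corollary~\ref{corWidth} cannot be dropped, even under uniformly positive isotropic curvature. Appendix~\ref{appA} contains a lemma on intersection forms that is needed for Corollary~\ref{corHalf}.

\section{Preliminaries}\label{sec2}

\subsection{Geometric preliminaries}

All forms are real. The operator $d+d^*$ is the Dirac operator of the exterior bundle, and its square is the Hodge Laplacian
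\begin{equation}\label{eqWei}
\Delta=dd^*+d^*d=\nabla^*\nabla+\cR .
\end{equation}
We write $\Delta_0$ for the nonnegative Laplacian on functions.

The \emph{isotropic curvature} of an orthonormal frame $e_1,\dots,e_4$ is
\[
K_{13}+K_{14}+K_{23}+K_{24}-2R_{1234},
\]
where $K_{ab}$ denotes sectional curvature. Equivalently, it is $\la \mathrm{Rm}\,\xi,\bar\xi\ra$, where $\mathrm{Rm}$ is the curvature operator and $\xi=(e_1+ie_2)\wedge(e_3+ie_4)$. The manifold has positive isotropic curvature if this number is positive for every such frame.

\begin{example}\label{exCurv}
\begin{enumerate}[(i)]
\item Let $n=2q\geq 4$. In a suitable orthonormal basis a two-form reads $\omega=\sum_{j=1}^q\lambda_j\,e^{2j-1}\wedge e^{2j}$. Let $I^\pm_{jk}$ be the isotropic curvature of the frame $e_{2j-1},e_{2j},e_{2k-1},\pm e_{2k}$. Then, by \cite{MW,Sea},
\[
\la\cR\omega,\omega\ra=\frac12\sum_{j<k}\Big[(\lambda_j+\lambda_k)^2I^+_{jk}+(\lambda_j-\lambda_k)^2I^-_{jk}\Big].
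\]
Hence $\cR\geq(q-1)\kappa$ on two-forms if all isotropic curvatures are at least $\kappa$.
\item On an oriented four-manifold $\Delta$ preserves the parallel subbundle $\Lambda^+$ of self-dual two-forms, and there $\cR=\frac13\mathrm{scal}-2W^+$. Half positive isotropic curvature means that this endomorphism is positive definite. This is the case when $W^+=0$ and $\mathrm{scal}>0$.
\end{enumerate}
\end{example}

In Sections~\ref{sec3} and~\ref{sec4}, $M$ is complete and connected, $E$ denotes either $\Lambda^2T^*M$ or, on an oriented four-manifold, $\Lambda^+$, and we assume that
\begin{equation}\label{eqHyp}
\Ric\geq -K,\qquad \cR\geq\sigma>0\ \text{ on } E .
\end{equation}
The letter $C$ denotes constants that depend only on $n,K,\sigma$ and may change from line to line.

\subsection{Analytic preliminaries}

On a complete manifold $d+d^*$ and $\Delta$ are essentially self-adjoint on compactly supported smooth forms. If $\omega$ is in the $L^2$ domain of $\Delta$, then $d\omega$ and $d^*\omega$ are in $L^2$. A smooth $L^2$ form annihilated by $\Delta$ is closed and coclosed. By \eqref{eqWei} and \eqref{eqHyp} we have $\Delta\geq\sigma$ on $L^2(E)$, so $\Delta^{-1}$ is bounded on $L^2(E)$.

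We will use Bishop--Gromov volume comparison freely. We also need the mean value inequality, which follows by Moser iteration from the local Sobolev inequality of \cite{SC}. Let $j\in\{1,3\}$ and $p\in\{1,2\}$. If $u\geq0$ is locally Lipschitz and $\Delta_0u\leq Ku$ weakly on $B(z,j+1)$, then
\begin{equation}\label{eqMV}
\sup_{B(z,j)}u^p\leq\frac{C}{V(z,1)}\int_{B(z,j+1)}u^p\,dv .
\end{equation}

\section{Semigroup and Resolvent Estimates}\label{sec3}

In this section we compare $\Delta^{-1}$ on $E$ with a scalar resolvent, and deduce weighted estimates at both ends of the $L^p$ scale. Kato's inequality and \eqref{eqWei} give
\begin{equation}\label{eqKato}
\Delta_0|\omega|+\sigma|\omega|\leq|\Delta\omega|,\qquad
\Delta_0|\theta|-K|\theta|\leq|\Delta\theta|
\end{equation}
in the weak sense, for smooth sections $\omega$ of $E$ and smooth one-forms $\theta$. Let $G(x,y)\geq 0$ be the integral kernel of $(\Delta_0+\sigma)^{-1}$. It is symmetric in $x$ and $y$.

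\begin{lem}\label{lemDom}
For every $\beta\in L^2(E)$ and almost every $x$,
\[
|\Delta^{-1}\beta|(x)\leq\int_M G(x,y)\,|\beta|(y)\,dv(y).
\]
\end{lem}

\begin{proof}
The operator $\Delta-\sigma$ on $E$ is a connection Laplacian plus a nonnegative endomorphism. The domination theorem of Hess, Schrader and Uhlenbrock \cite{HSU}, applied as in \cite[Proposition~3.2]{CG}, gives
\[
|e^{-t\Delta}\beta|\leq e^{-\sigma t}e^{-t\Delta_0}|\beta| .
\]
It remains to integrate over $t\in(0,\infty)$.
\end{proof}

The next lemma replaces the assumption of subexponential volume growth in \cite{CG,Stu}.

\begin{lem}\label{lemSchur}
There is $\eps=\eps(n,K,\sigma)\in(0,1]$ such that
\[
\sup_{x\in M}\int_M G(x,y)\,e^{\eps\,d(x,y)}\,dv(y)\leq C .
\]
\end{lem}

\begin{proof}
Fix $x$ and put $r=d(x,\cdot)$ and $s=\sqrt{1+r^2}$. By Laplacian comparison, $-\Delta_0r\leq (n-1)/r+\sqrt{(n-1)K}$ weakly. Hence
\[
|\nabla s|\leq1,\qquad -\Delta_0s\leq a:=n+\sqrt{(n-1)K}.
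\]
Let $\eps=\min\{1,\sigma/(2a+2)\}$ and $\phi=e^{\eps s}$. Then $-\Delta_0\phi\leq(\eps a+\eps^2)\phi$, so that
\[
(\Delta_0+\sigma)\phi\geq\tfrac{\sigma}{2}\,\phi
\]
weakly. Take $f\in C_c^\infty(M)$ with $0\leq f\leq\phi$. On a smooth bounded domain $\Omega$, the Dirichlet solution of $(\Delta_0+\sigma)u_\Omega=f$ satisfies $u_\Omega\leq 2\phi/\sigma$ by the weak maximum principle. As $\Omega$ exhausts $M$, the functions $u_\Omega$ increase to $(\Delta_0+\sigma)^{-1}f$. Evaluating at $x$ and letting $f$ increase to $\phi$, we get
\[
\int_MG(x,y)\phi(y)\,dv(y)\leq 2e^{\eps}/\sigma .
\]
Since $\phi\geq e^{\eps r}$, the lemma follows.
\end{proof}

From now on $\eps$ denotes this constant.

\begin{prop}\label{propRes}
Let $\beta\in C_c^\infty(E)$ be supported in a compact set $Z$, and let $\omega=\Delta^{-1}\beta$. Then $\omega$ is smooth, and
\begin{align}
|\omega|(x)&\leq C\,\|\beta\|_{L^\infty}\,e^{-\eps\,d(x,Z)}\quad\text{for all }x\in M,\label{eqInf}\\
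\int_M|\omega|(x)\,e^{\eps\,d(x,Z)}\,dv(x)&\leq C\,\|\beta\|_{L^1}.\label{eqOne}
\end{align}
\end{prop}

\begin{proof}
Smoothness follows from elliptic regularity. Since $d(x,Z)\leq d(x,y)$ for $y\in Z$, Lemma~\ref{lemDom} gives
\[
|\omega|(x)\,e^{\eps d(x,Z)}\leq\int_MG(x,y)\,e^{\eps d(x,y)}\,|\beta|(y)\,dv(y).
\]
Lemma~\ref{lemSchur} yields \eqref{eqInf} directly. It yields \eqref{eqOne} after integration in $x$, because $G$ is symmetric.
\end{proof}

\section{Primitives with $L^1$ and $L^\infty$ Decay}\label{sec4}

Given a compactly supported one-form $\alpha$, we now construct a second primitive of $d\alpha$ which is small away from the support of $d\alpha$. Set
\begin{equation}\label{eqTheta}
\begin{aligned}
\omega&=\Delta^{-1}d\alpha, & \theta&=d^*\omega &&\text{if }E=\Lambda^2T^*M,\\
\omega&=\Delta^{-1}d^+\alpha, & \theta&=2d^*\omega &&\text{if }E=\Lambda^+,
\end{aligned}
\end{equation}
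where $d^+\alpha=\frac12(1+*)d\alpha$. The following lemma is the reason why half of the curvature condition suffices in dimension four.

\begin{lem}\label{lemClosed}
In both cases $\alpha-\theta$ is closed.
\end{lem}

\begin{proof}
Let $E=\Lambda^2T^*M$. The form $d\omega$ is in $L^2$ and satisfies $\Delta d\omega=dd\alpha=0$, so it is coclosed. Therefore $d\theta=dd^*\omega=\Delta\omega=d\alpha$.

Let $E=\Lambda^+$. Since $\omega$ is self-dual, $d^*d\omega=*\,dd^*\omega$, and so $d^+\theta=\Delta\omega=d^+\alpha$. Thus $\xi=\alpha-\theta$ is in $L^2$ and $d\xi$ is anti-self-dual. For a compactly supported Lipschitz function $\chi$, Stokes' theorem applied to $\chi^2\xi\wedge d\xi$ gives
\[
\int_M\chi^2|d\xi|^2\,dv=2\int_M\chi\,d\chi\wedge\xi\wedge d\xi .
\]
Hence $\|\chi\,d\xi\|_{L^2}\leq2\|d\chi\|_{L^\infty}\|\xi\|_{L^2}$. By completeness we can let $\chi\to1$ with $\|d\chi\|_{L^\infty}\to0$, and we conclude that $d\xi=0$.
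\end{proof}

To transfer the estimates from $\omega$ to $\theta$ we need a local gradient bound.

\begin{lem}\label{lemLocal}
If $\omega$ is a smooth section of $E$ with $\Delta\omega=0$ on $B(z,4)$, then
\[
\sup_{B(z,1)}|d^*\omega|\leq\frac{C}{V(z,1)}\int_{B(z,4)}|\omega|\,dv .
\]
\end{lem}

\begin{proof}
We also have $\Delta d^*\omega=0$ on $B(z,4)$. By \eqref{eqKato}, inequality \eqref{eqMV} applies to both $|\omega|$ and $|d^*\omega|$. Let $\chi$ be a $1$-Lipschitz function that equals $1$ on $B(z,2)$ and vanishes outside $B(z,3)$. Pairing $\Delta\omega=0$ with $\chi^2\omega$ and integrating by parts gives
\[
\int_M\chi^2\big(|d\omega|^2+|d^*\omega|^2\big)\,dv\leq4\int_M|d\chi|^2|\omega|^2\,dv .
\]
Together with \eqref{eqMV} for $p=2$, $j=1$, and volume comparison, this shows that
\[
\sup_{B(z,1)}|d^*\omega|^2\leq\frac{C}{V(z,1)}\int_{B(z,3)}|\omega|^2\,dv\leq C\sup_{B(z,3)}|\omega|^2 .
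\]
Now apply \eqref{eqMV} to $|\omega|$ with $p=1$, $j=3$.
\end{proof}

\begin{prop}\label{propPrim}
Let $\alpha$ be a compactly supported smooth one-form, let $Z$ be a compact set containing the support of $d\alpha$, and define $\theta$ by \eqref{eqTheta}.
\begin{enumerate}[(a)]
\item If $d(z,Z)\geq5$, then $|\theta|(z)\leq C\,\|d\alpha\|_{L^\infty}\,e^{-\eps\,d(z,Z)}$.
\item Let $z_0,\dots,z_N$ be points with $d(z_i,z_j)>1$ whenever $|i-j|\geq2$. Suppose that $d(z_j,Z)\geq T\geq5$ and $V(z_j,1)\geq v>0$ for all $j$. Then
\[
\sum_{j=0}^N\ \sup_{B(z_j,1)}|\theta|\leq C\,v^{-1}e^{-\eps T}\,\|d\alpha\|_{L^1},
\]
where $C$ does not depend on $N$.
\end{enumerate}
\end{prop}

\begin{proof}
The form $\omega$ is harmonic outside $Z$. Part (a) follows from Lemma~\ref{lemLocal}, volume comparison and \eqref{eqInf}.

In part (b), the balls $B(z_j,\frac12)$ with even $j$ are pairwise disjoint, and so are those with odd $j$. By volume comparison, each point of $M$ lies in at most $C$ of the balls $B(z_j,4)$. Lemma~\ref{lemLocal} therefore bounds the sum by
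\[
\frac Cv\int_{\{d(\cdot,Z)\geq T-4\}}|\omega|\,dv ,
\]
and the claim follows from \eqref{eqOne}.
\end{proof}

\section{The Large Scale Geometry of $M$}\label{sec5}

We begin with the estimate for detours. The idea is to take a one-form $\alpha$ that has integral $1$ along the geodesic and vanishes along the detour, while $d\alpha$ is supported far from both curves.

\begin{proof}[Proof of Theorem~\ref{thmDetour}]
Let $\gamma\colon[-a,b]\to M$ be the unit speed minimizing geodesic, with $\gamma(-a)=x$, $\gamma(0)=m$ and $\gamma(b)=y$. Put
\[
R=d(m,c),\qquad v=\inf_{z\in c}V(z,1)>0 .
\]
Note that $a,b\geq R$. We will choose a radius $r\geq17$ that depends only on $n,K,\sigma$. Since $v\leq C$ by Bishop's inequality, we may assume that $R\geq r+6$.\medskip

\emph{Step 1: the form $\alpha$.} Let $h=d(x,\cdot)-a$. This function is $1$-Lipschitz, and $h(\gamma(s))=s$. By smoothing $h$ and $d(m,\cdot)$ and composing with cut-off functions, we find smooth $f,\chi\colon M\to[0,1]$, with gradients bounded by an absolute constant, such that
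\begin{align*}
f&=0\ \text{ where }h\leq-1, & f&=1\ \text{ where }h\geq1,\\
\chi&=1\ \text{ on }B(m,r), & \chi&=0\ \text{ outside }B(m,r+1).
\end{align*}
Set $\alpha=\chi\,df$. Then $d\alpha=d\chi\wedge df$ is supported in the compact set
\[
Z=\{z: |h(z)|\leq1,\ r\leq d(m,z)\leq r+1\},
\]
and $\|d\alpha\|_{L^\infty}$ is bounded by an absolute constant. Along $\gamma$ the form $df$ vanishes for $|s|>1$, and $\chi=1$ for $|s|\leq1$. Hence
\begin{equation}\label{eqAlpha}
\int_\gamma\alpha=f(y)-f(x)=1 .
\end{equation}
Define $\theta$ by \eqref{eqTheta}. If $Z$ is empty then $\theta=0$, and the estimates below are trivial.\medskip

\emph{Step 2: the geodesic.} For $z\in Z$ we have $d(\gamma(s),z)\geq|h(\gamma(s))-h(z)|\geq|s|-1$, and also $d(\gamma(s),z)\geq r-|s|$. Averaging these bounds with weights $\frac23$ and $\frac13$ gives
\[
d(\gamma(s),Z)\geq\tfrac13\big(|s|+r-2\big)\geq5 .
\]
By Proposition~\ref{propPrim}(a),
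\[
\Big|\int_\gamma\theta\Big|\leq C\int_\R e^{-\eps(|s|+r)/3}\,ds\leq C\,e^{-\eps r/3},
\]
where $C$ does not depend on $r$. We now fix $r$ so that
\begin{equation}\label{eqGeo}
\Big|\int_\gamma\theta\Big|\leq\frac12 .
\end{equation}
With this choice $\|d\alpha\|_{L^1}\leq C\,V(m,r+1)\leq C$.\medskip

\emph{Step 3: the detour.} Choose points $z_0=x,z_1,\dots,z_N=y$ on $c$ with $d(z_j,z_{j+1})\leq1$ for all $j$, and with $N$ as small as possible. By minimality, $d(z_i,z_j)>1$ whenever $|i-j|\geq2$. Let $c'$ be the path that joins consecutive points by minimizing geodesics. It stays at distance at least $R-1>r+1$ from $m$, so $\alpha$ vanishes along $c'$. Moreover, $d(z_j,Z)\geq R-r-1\geq5$ for all $j$. Proposition~\ref{propPrim}(b) gives
\begin{equation}\label{eqDet}
\Big|\int_{c'}\theta\Big|\leq\sum_{j=0}^N\ \sup_{B(z_j,1)}|\theta|\leq C\,v^{-1}e^{-\eps R}.
\end{equation}

\emph{Step 4: conclusion.} By Lemma~\ref{lemClosed} and the assumption $H^1(M;\R)=0$, the form $\alpha-\theta$ is exact. Its integrals along $\gamma$ and $c'$ therefore agree. Using \eqref{eqAlpha}, \eqref{eqGeo} and \eqref{eqDet} we obtain
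\[
\frac12\leq\int_\gamma(\alpha-\theta)=-\int_{c'}\theta\leq C\,v^{-1}e^{-\eps R}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corWidth}]
By Theorem~\ref{thmDetour} there is a number $\delta\leq C\log(2+1/v)$ with the following property:
\begin{equation}\label{eqBottle}
\parbox{0.8\textwidth}{every path from $x$ to $y$ comes within distance $\delta$ of every point of every minimizing geodesic from $x$ to $y$.}
\end{equation}
By Manning's bottleneck criterion \cite[Theorem~4.6]{Man}, a geodesic space with this property, even just for midpoints, is quasi-isometric to a simplicial tree.

The width bound is a standard consequence. Fix $o\in M$. Let $x,y$ lie in the same component of an annulus $A_t=\{t<d(o,\cdot)<t+2\}$. If $t<\delta$, then $d(x,y)\leq2\delta+4$. Otherwise let $m$ be the point at distance $t-\delta$ from $o$ on a minimizing geodesic from $o$ to $x$. Apply \eqref{eqBottle} to the path that follows a minimizing geodesic from $o$ to $y$ and then runs to $x$ inside $A_t$. All points of $A_t$ are at distance more than $\delta$ from $m$. Hence the geodesic from $o$ to $y$ contains a point $z$ with $d(z,m)\leq\delta$. Then $d(o,z)\geq t-2\delta$, and
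\[
d(x,y)\leq d(x,m)+d(m,z)+d(z,y)\leq(\delta+2)+\delta+(2\delta+2).
\]
The components of the sets $A_t$, for integers $t\geq-1$, thus form an open cover of multiplicity at most two by sets of diameter at most $4\delta+4$. A subordinate partition of unity defines the required map to the nerve of this cover, which is a graph.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMain}]
Since $M$ is closed, its universal cover $\widetilde M$ satisfies \eqref{eqHyp} for some $K$ and $\sigma$, and the volumes of its unit balls are bounded below. By Corollary~\ref{corWidth}, $\widetilde M$ is quasi-isometric to a tree, and by the \v{S}varc--Milnor lemma so is $\pi_1(M)$. A finitely generated group that is quasi-isometric to a tree is virtually free. This is a well-known consequence of the theorems of Stallings and Dunwoody; see \cite[Chapter~20]{DK}.
\end{proof}

\section{Positive and Half Positive Isotropic Curvature}\label{sec6}

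\begin{proof}[Proof of Corollary~\ref{corPIC}]
By Example~\ref{exCurv}(i) and Theorem~\ref{thmMain}, $M$ has an orientable finite cover $M'$ with free fundamental group. Gadgil and Seshadri \cite{GS} proved that a closed orientable manifold of dimension $n\geq5$, with positive isotropic curvature and free fundamental group, is homeomorphic to a connected sum of copies of $S^{n-1}\times S^1$. The simply connected case is \cite{MM}.

Let $n=6$. Smooth structures on $M'$ are classified up to isotopy by homotopy classes of maps $M'\to TOP/O$ \cite{KS}. The only nonzero group $\pi_i(TOP/O)$ with $i\leq6$ is $\pi_3=\Z/2$, and $H^3(M';\Z/2)=0$. Hence the smooth structure is unique.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corHalf}]
By Theorem~\ref{thmMain} we may pass to a finite cover and assume that $F=\pi_1(M)$ is free, of rank $k$. We use the following facts about closed oriented four-manifolds with free fundamental group \cite{Hil}. The module $\pi_2(M)$ is free over $\Z F$, of some finite rank $l$. The equivariant intersection form $\lambda$ on it is nonsingular. Finally, $F$ and the isometry class of $\lambda$ determine the homotopy type of $M$.

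Let $N$ be a normal subgroup of finite index in $F$, and let $M_N$ be the corresponding cover. Since $N$ is free, $H_2(M_N;\Z)$ is the group of $N$-coinvariants of $\pi_2(M)$, and the intersection form of $M_N$ is induced by $\lambda$. By \eqref{eqWei}, $M_N$ has no nonzero harmonic self-dual two-forms, so its intersection form is negative definite. Donaldson's theorem \cite{Don}, which holds for arbitrary fundamental groups, shows that this form is diagonalizable over $\Z$.

We can therefore apply Lemma~\ref{lemForm} to $-\lambda$. It shows that $\lambda$ is represented by minus the identity matrix of size $l$. This is the equivariant intersection form of $\#\,k\,(S^3\times S^1)\,\#\,l\,\CPb$.
\end{proof}

\section{Two Examples}\label{sec7}

\subsection{All virtually free groups occur}

\begin{prop}\label{propReal}
Every finitely generated virtually free group $\Gamma$ is the fundamental group of a closed manifold on which $\cR$ is positive on two-forms.
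\end{prop}

\begin{proof}
The group $\Gamma$ acts cocompactly, with finite stabilizers, on a locally finite tree $T$ \cite{KPS}. After subdividing we may assume that adjacent vertices lie in different orbits. Let $F$ be a free normal subgroup of finite index, and put $Q=\Gamma/F$. Then $F$ acts freely on $T$, and distinct edges at a vertex have distinct images in $T/F$.

Take the permutation representation of $Q$ on the edges of $T/F$, and add a trivial summand so that its unit sphere $S$ has even dimension at least four. Each edge $e$ of $T$ determines a basis vector $p_e\in S$. Take one copy of $S$ for each vertex of $T$. For each edge $e$, form the connected sum at $p_e$ of the two copies at its ends, always using the same small rotationally symmetric neck. By \cite{MW} the neck can be chosen so that the resulting manifold $X$ has positive isotropic curvature. This manifold is simply connected, and $\Gamma$ acts on it properly, cocompactly and isometrically.

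Embed $Q$ in a group $U=SU(q)$, $q\geq2$, equipped with a bi-invariant metric. Finite subgroups of $\Gamma$ inject into $Q$, so the diagonal action of $\Gamma$ on $X\times U$ is free. On two-forms over $X\times U$, the endomorphism $\cR$ is the direct sum of $\cR_X$, $\Ric_X\otimes1+1\otimes\Ric_U$ and $\cR_U$. The first summand is positive by Example~\ref{exCurv}(i). The second is positive once the metric of $U$ is scaled down. For the third, $U$ is a simply connected symmetric space with nonnegative curvature operator, so $\cR_U\geq0$ and its kernel is spanned by parallel forms. This kernel is zero because $b_2(U)=0$. Thus $(X\times U)/\Gamma$ is the required manifold.
\end{proof}

\subsection{A collapsing example}

Warped products with small fibers are a familiar source of counterexamples to width estimates; compare Xu \cite{Xu} for intermediate curvature. The following one is elementary, and we make no claim of priority for it.

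\begin{prop}\label{propEx}
Let $n\geq4$, let $r$ be the distance to a point of $\HH^2$, and put $\rho=\tau(\cosh r)^{-1/2}$. If $\tau>0$ is small enough, then the complete metric $g_{\HH^2}+\rho^2g_{S^{n-2}}$ on $\HH^2\times S^{n-2}$ has Ricci curvature bounded below and isotropic curvature at least $\frac14$.
\end{prop}

\begin{proof}
Since $\mathrm{Hess}\cosh r=\cosh r\cdot g_{\HH^2}$, we have
\[
H:=-\rho^{-1}\mathrm{Hess}\,\rho=\tfrac12\,g_{\HH^2}-\tfrac34\tanh^2r\,dr^2 .
\]
Hence $\|H\|\leq\frac12$ and $\operatorname{tr}H\geq\frac14$. Write a tangent space as $P\oplus P'$, with $P$ tangent to $\HH^2$. The curvature operator acts as $-1$ on $\Lambda^2P$, as $H\otimes1$ on $P\otimes P'$, and as
\[
A=\rho^{-2}\big(1-|\nabla\rho|^2\big)\geq\tau^{-2}-\tfrac14
\]
on $\Lambda^2P'$. In particular, the Ricci curvature is bounded below.

Let $\xi=z\wedge w$ be a unit complex bivector that spans a totally isotropic plane. Suppose first that its component in $\Lambda^2P'$ vanishes. Then the plane meets $P\otimes\mathbb C$, so we can take $w=(e_1\pm ie_2)/\sqrt2$ for an orthonormal basis $e_1,e_2$ of $P$. We can also take $z$ to be a unit vector orthogonal to $w$ for the Hermitian product. By isotropy, $z$ is orthogonal to $w$ for the bilinear product as well. Hence $z\in P'\otimes\mathbb C$, and
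\[
\la\mathrm{Rm}\,\xi,\bar\xi\ra=H(w,\bar w)=\tfrac12\operatorname{tr}H\geq\tfrac18 .
\]
The pairs $(H,\xi)$ range over a compact set, and $A$ multiplies the squared norm of the component of $\xi$ in $\Lambda^2P'$. It follows that $\la\mathrm{Rm}\,\xi,\bar\xi\ra\geq\frac1{16}$ for all such pairs when $A$ is large enough. The bivector that defines the isotropic curvature has squared norm $4$, which gives the stated bound.
\end{proof}

This manifold is simply connected and contains an isometric copy of $\HH^2$. It therefore has no continuous map to a graph with uniformly bounded fibers. For even $n$ it satisfies the hypotheses of Theorem~\ref{thmDetour}, so the volume bound in Corollary~\ref{corWidth} is necessary. Moreover, $V(z,1)$ is comparable to $e^{-(n-2)r(z)/2}$. Taking for $\gamma$ a diameter of a large disc about the origin of $\HH^2$, and for $c$ half of its boundary circle, we see that the decay in Theorem~\ref{thmDetour} cannot be faster than exponential.

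\appendix
\section{Definite Forms over Free Groups}\label{appA}

Donaldson's theorem was applied to finite covers, in order to constrain forms over $\Z[\Z]$, in \cite{FHMT}. We need the following general statement.

\begin{lem}\label{lemForm}
Let $F$ be a finitely generated free group, and let $\lambda$ be a nonsingular Hermitian form on $L=(\Z F)^l$. Suppose that for every normal subgroup $N$ of finite index, the induced integral form on $L_N=\Z[F/N]^l$ has an orthonormal basis. Then $\lambda$ is represented by the identity matrix in some $\Z F$-basis of $L$.
\end{lem}

\begin{proof}
View $L$ as the group of finitely supported functions $F\to\Z^l$. The coefficient of the identity in $\lambda$ is an $F$-invariant symmetric form
\[
\la x,y\ra=\sum_{g,h\in F}x(g)^TA(g^{-1}h)\,y(h),
\]
where $A\in GL_l(\Z F)$. The induced form $\la\cdot,\cdot\ra_N$ on $L_N$ is given in the same way by the image $A_N$ of $A$. Let $\varrho\geq1$ bound the word length on the support of $A$, and let $B$ be the sum of the operator norms of the coefficients of $A^{-1}$.

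Since $F$ is residually finite, a nonzero $x\in L$ has a nonzero image with the same square in some $L_N$. Hence $\la\cdot,\cdot\ra$ is positive definite. We call vectors of square one \emph{unit vectors}.

Each $A_N$ is positive definite, and $A_N^{-1}$ has norm at most $B$ on $\ell^2$. Hence $\la x,x\ra_N\geq B^{-1}\|x\|_{\ell^2}^2$, and a unit vector $x\in L_N$ is supported on at most $B$ points of $F/N$. Its support cannot be split into two nonempty sets at distance more than $\varrho$. Otherwise $x$ would be an orthogonal sum of two nonzero integral vectors, and its square would be at least $2$. So the support lies in a ball of radius $B\varrho$.

Call $N$ \emph{deep} if it contains no nontrivial element of length at most $(2B+1)\varrho$. For deep $N$, such a ball lifts bijectively to $F$, and the lift of $x$ is a unit vector of $L$. Thus $L_N$ is generated by the images of the unit vectors of $L$.

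By the Cauchy--Schwarz inequality, two unit vectors of $L$ are either orthogonal or equal up to sign. Choose a set $\mathcal U$ containing one vector from each pair $\pm x$ of unit vectors. For $y\in L$, Bessel's inequality shows that
\[
y'=y-\sum_{x\in\mathcal U}\la y,x\ra\,x
\]
is a finite sum. The vector $y'$ is orthogonal to all unit vectors, and these are permuted by $F$. For deep $N$ its image in $L_N$ is therefore orthogonal to a generating set, and so it vanishes. By residual finiteness, $y'=0$.

Hence $\mathcal U$ is an orthonormal $\Z$-basis of $L$. The group $F$ acts freely on the pairs $\pm x$, because it is torsion-free and each $x$ has finite support. A set of orbit representatives is then a $\Z F$-basis of $L$ in which $\lambda$ is the identity matrix.
\end{proof}

\end{document}
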